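\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\add}{\operatorname{add}}

\title{Derived McKay correspondence for minimal models of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $G \subset GL(n,\mathbf{C})$ be a finite subgroup and let $Y$ be a relative minimal model of $\mathbf{C}^n/G$.
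Kawamata \cite{toricIII} proved that the derived category of $Y$, regarded as a stack, is a semi-orthogonal component of that of $[\mathbf{C}^n/G]$ if $G$ is abelian or if $n=2$.
His proof compares derived categories along a toric minimal model program.
The purpose of this paper is to remove the hypotheses ``abelian'' and ``toric'' from these embedding theorems for terminal models of dimension $3$.

We first treat an arbitrary sequence of divisorial contractions, flips and flops of terminal threefolds (Theorem~\ref{steps}).
We then deduce the main result, the derived McKay correspondence for every finite subgroup of $GL(3,\mathbf{C})$ and every relative minimal model (Theorem~\ref{McKay}).
The argument is global, and shows that the derived category of a minimal threefold is contained in that of any smooth orbifold birational to it (Theorem~\ref{global}).

In the following statements, $S$ is a variety which is projective over an affine variety $\operatorname{Spec} R$.
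For a terminal threefold $Y$, we denote by $\tilde Y$ its canonical covering stack and by $\Perf(\tilde Y)$ the category of perfect complexes.
If $Y$ has only quotient singularities, then $\tilde Y$ is the smooth Deligne-Mumford stack used in \cite{toricIII}, and $\Perf(\tilde Y)=D^b(\coh(\tilde Y))$.

\begin{Thm}\label{steps}
Let $X=X_0 \dashrightarrow X_1 \dashrightarrow \dots \dashrightarrow X_m=Y$ be a sequence of divisorial contractions, flips and flops over $S$ between $\mathbf{Q}$-factorial terminal threefolds projective over $S$.
Assume that $X$ has only quotient singularities.
Then there is a fully faithful functor $\Phi: \Perf(\tilde Y) \to D^b(\coh(\tilde X))$.
If $Y$ also has only quotient singularities, then there is a semi-orthogonal decomposition
\[
D^b(\coh(\tilde X))=\langle \mathcal{C}, \Phi(D^b(\coh(\tilde Y))) \rangle .
\]
\end{Thm}

The intermediate varieties may have arbitrary terminal singularities.
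The toric case is \cite[Theorem~1~(b),(c)]{toricIII}, and the case of a smooth blowing up is in \cite{BO1}.
Flops were settled by Bridgeland \cite{Bridgeland}, Chen \cite{Chen}, Van den Bergh \cite{VdB} and Kawamata \cite{DK}.
Toroidal flips, including the Francia flip, are treated in \cite{Francia} and \cite{logcrep}; see also \cite{AC}.
To our knowledge, the case of a general flip was open.

The main result is the following:

\begin{Thm}\label{McKay}
Let $G \subset GL(3,\mathbf{C})$ be any finite subgroup, and let $Y \to \mathbf{C}^3/G$ be any $\mathbf{Q}$-factorial terminal relative minimal model.
Then there is a fully faithful functor
\[
\Phi: \Perf(\tilde Y) \to D^b(\coh([\mathbf{C}^3/G])).
\]
If $Y$ has only quotient singularities, then there is a semi-orthogonal decomposition
\[
D^b(\coh([\mathbf{C}^3/G]))=\langle \mathcal{C}, \Phi(D^b(\coh(\tilde Y))) \rangle .
\]
\end{Thm}

For $G \subset SL(3,\mathbf{C})$ this follows from Bridgeland-King-Reid \cite{BKR} and \cite{Bridgeland}.
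For surfaces, see \cite{IU} and \cite[Theorem~4]{toricIII}.
The closest earlier result is that of Kawamata \cite{GL3}.
For $G \subset GL(3,\mathbf{C})$, he embedded the derived category of one particular \emph{maximal} $\mathbf{Q}$-factorial terminalization.
He also stated the expectation that the category of a maximal terminalization contains that of a minimal one.
For maximal terminalizations with quotient singularities, this is a special case of the next theorem.

\begin{Thm}\label{global}
Let $(X,B)$ be a $3$-dimensional pair of quotient type which is projective over $S$, and let $\cX$ be the associated smooth Deligne-Mumford stack.
Let $Y$ be a $\mathbf{Q}$-factorial terminal threefold, projective over $S$ and birational to $X$ over $S$, such that $K_Y$ is nef over $S$.
Then there is a fully faithful functor $\Perf(\tilde Y) \to D^b(\coh(\cX))$.
If $Y$ has only quotient singularities, then its image is a semi-orthogonal component.
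\end{Thm}

The nefness of $K_Y$ cannot be replaced by a mere inequality of canonical divisors, because of the recent counterexamples of Zhang-Zhang \cite{ZZ}.

In particular we obtain the minimality conjecture of Bondal-Orlov (\cite{BO2}; see \cite[Conjecture~1.0.1]{Abuaf} for this formulation) for projective resolutions of threefolds:

\begin{Cor}\label{minimality}
Assume that $S$ is a threefold with canonical singularities which has a projective crepant resolution $Y \to S$.
Then $D^b(\coh(Y))$ is a semi-orthogonal component of $D^b(\coh(X))$ for every projective resolution $X \to S$.
\end{Cor}

In the proof of Theorem~\ref{steps} we do not compare the stacks $\tilde X_i$ with each other.
We go backwards from $Y$ to $X$, and construct on each $X_i$ a reflexive sheaf whose endomorphism algebra is Cohen-Macaulay.
Such sheaves are a non-Gorenstein version of the modifying modules of Iyama-Wemyss \cite{IW}.
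We show that their categories can be pushed down along a small contraction on which $K$ is nef (Proposition~\ref{down}), and pulled up along any contraction of the minimal model program (Proposition~\ref{up}).
The tools are Cohen-Macaulay approximations \cite{AB}, universal extensions as in \cite{VdB} and \cite{HP}, and the elementary modifications of Langton \cite{Langton} in the form used by Chen-Sun \cite{CS}.
No classification of flips or of finite groups is needed.

Our results fall short of the full conjecture in two respects.
The method is specific to dimension $3$.
Also, in contrast to \cite{toricIII} and \cite{GL3}, we do not decompose the complement $\mathcal{C}$ into derived categories of varieties.

\section{Preliminaries}

We work over $\mathbf{C}$, and refer to \cite{KM} and \cite{KMM} for the minimal model program.
Except in local arguments, all threefolds are normal and projective over $S$.
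All the functors that we construct are exact and $R$-linear.

A \emph{divisorial contraction} $g: X \to X'$ between $\mathbf{Q}$-factorial terminal threefolds is a projective birational morphism whose exceptional locus is a prime divisor $E$.
Then $-E$ is $g$-ample and $K_X=g^*K_{X'}+aE$ with $a>0$.
A \emph{flip} (resp. \emph{flop}) $X \dashrightarrow X'$ is given by small projective birational morphisms $g: X \to Z$ and $h: X' \to Z$ such that $-K_X$ and $K_{X'}$ are ample (resp. numerically trivial) over $Z$.

We use the following form of the vanishing theorem (\cite[1-2-5, 1-2-6]{KMM}).
If $g: X \to Z$ is projective and birational, $X$ is terminal, and $D$ is a $\mathbf{Q}$-Cartier Weil divisor such that $D-K_X$ is $g$-nef, then $R^ig_*\cO_X(D)=0$ for $i>0$.
Terminal threefold singularities are isolated and rational.
Hence the same is true for the base $Z$ of a flip or a flop.

Let $g: X \to Z$ be a proper morphism from a Cohen-Macaulay threefold to an affine variety, let $z \in Z$ be a closed point, and let $F=g^{-1}(z)$.
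For $c \in D^b(\coh(X))$, Grothendieck duality and local duality give
\begin{equation}\label{duality}
H^i_F(X,c) \cong \bigl(H^{3-i}(X,R\sHom(c,\omega_X))_z\bigr)^{\vee},
\end{equation}
where $\vee$ is the Matlis dual.

A pair $(X,B)$ is of \emph{quotient type} if $X$ is the coarse space of a smooth Deligne-Mumford stack $\cX$ with trivial generic stabilizer such that $K_X+B$ pulls back to $K_{\cX}$.

Let $X$ be a terminal threefold.
Its \emph{canonical covering stack} $\pi: \tilde X \to X$ is locally the quotient stack of the index one cover by its cyclic Galois group.
It is Gorenstein, $\pi$ is an isomorphism outside a finite set, and $\pi_*$ is exact.
It is smooth if $X$ has only quotient singularities (\cite{Reid}).

Reflexive sheaves $P$ on $X$ correspond to reflexive sheaves $\tilde P$ on $\tilde X$ by $P=\pi_*\tilde P$, and $\sHom(P,Q)=\pi_*\sHom(\tilde P,\tilde Q)$.
They are locally free outside a finite set.
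For a Weil divisor $D$, we write $P(D)$ for the reflexive hull of $P \otimes \cO_X(D)$.
We fix $r>0$ such that $rK_X$ is Cartier, and put
\[
\Theta_X=\bigoplus_{k=0}^{r-1}\cO_X(kK_X).
\]

For a coherent sheaf of algebras $\cA$, a complex of right $\cA$-modules is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of direct summands of finite free modules.
These form a category $\Perf(\cA)$.

A non-zero reflexive sheaf $P$ on a normal threefold $X$ is called \emph{modifying} if $\sEnd(P)$ has depth $3$ at every closed point.
We put
\[
\Perf(X,P)=\Perf(\sEnd(P)).
\]
We write $Q \in \add P$ if $Q$ is locally a direct summand of a finite sum of copies of $P$.
In this case $\sHom(P,Q)$ is a locally projective $\sEnd(P)$-module.

If $X$ is terminal, then $\tilde\Theta_X$ is a vector bundle whose fibers contain every character of every stabilizer.
Thus $\Theta_X$ is modifying, and $\pi_*\sHom(\tilde\Theta_X,-)$ gives an equivalence
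\begin{equation}\label{morita}
\Perf(\tilde X) \cong \Perf(X,\Theta_X).
\end{equation}
The same holds for any vector bundle on $\tilde X$ having $\tilde\Theta_X$ as a direct summand.

We recall the usual tilting criterion:

\begin{Lem}\label{criterion}
Let $g: X \to Z$ be a projective morphism, and let $\cA$ and $\cB$ be coherent algebras on $X$ and $Z$.
Let $\cK$ be a $(g^{-1}\cB,\cA)$-bimodule which is perfect over $\cA$ and such that $\cB \to Rg_*R\sHom_{\cA}(\cK,\cK)$ is an isomorphism.
Then
\[
\Phi=g^{-1}(-)\otimes^L_{g^{-1}\cB}\cK: \Perf(\cB) \to \Perf(\cA)
\]
is fully faithful.
It is an equivalence if, over each affine open subset of $Z$, $\cK$ generates the derived category of quasi-coherent $\cA$-modules.
\end{Lem}

\begin{proof}
The morphism $R\sHom_{\cB}(a,b) \to Rg_*R\sHom_{\cA}(\Phi a,\Phi b)$ is an isomorphism for $a=b=\cB$.
Since the question is local on $Z$, it is an isomorphism for all perfect $a$ and $b$.

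Under the last assumption, any $c \in \Perf(\cA)$ belongs, locally over $Z$, to the thick subcategory generated by $\cK$ (\cite{Neeman}).
Hence $b=Rg_*R\sHom_{\cA}(\cK,c)$ is perfect and $\Phi b \to c$ is an isomorphism.
\end{proof}

For reflexive sheaves $P,Q$ on a terminal threefold $X$, we put
\[
\cE(P,Q)=\pi_*\sExt^1_{\tilde X}(\tilde P,\tilde Q).
\]
This is a sheaf of finite length.

\begin{Lem}\label{depth}
For a closed point $x$, there is an injection $\cE(P,Q)_x \to H^2_x(\sHom(P,Q))$.
It is bijective if $\tilde Q$ is Cohen-Macaulay.
\end{Lem}

\begin{proof}
Near $x$, take an exact sequence $0 \to \tilde N \to \tilde V \to \tilde P \to 0$ with $\tilde V$ locally free.
It gives an exact sequence
\[
0 \to \sHom(P,Q) \to \sHom(V,Q) \to \sHom(N,Q) \to \cE(P,Q) \to 0.
\]
The two middle terms have depth at least $2$.
Therefore $\cE(P,Q)_x$ is the kernel of $H^2_x(\sHom(P,Q)) \to H^2_x(\sHom(V,Q))$.
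The last group vanishes if $\tilde Q$ is Cohen-Macaulay.
\end{proof}

\section{Embedding theorem for terminal threefolds}

This section is devoted to Theorem~\ref{steps}.
We first show that a modifying sheaf can be replaced by one containing $\Theta_X$.

\begin{Lem}\label{enlarge}
Let $P$ be a modifying sheaf on a terminal threefold $X$.
Then there are a modifying sheaf $P'$ having $\Theta_X$ as a direct summand and a fully faithful functor $\Perf(X,P) \to \Perf(X,P')$.
If $\tilde X$ is smooth, then we can take $P'$ such that $\Perf(X,P') \cong D^b(\coh(\tilde X))$.
\end{Lem}

\begin{proof}
Since $\tilde X$ is Gorenstein and $\tilde P$ has depth at least $2$, the sheaf $\sExt^i(\tilde P,\cO_{\tilde X})$ vanishes for $i \ge 2$.
It has finite length for $i=1$.
Take an ample Cartier divisor $H$ such that $H^2(X,\sHom(P,\Theta_X(H)))=0$.
For $V=\Theta_X(H)^{\oplus s}$ with $s$ large, there is a surjection $\tilde V^* \to \sExt^1(\tilde P,\cO_{\tilde X})$.
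We regard it as a section of $\sExt^1(\tilde P,\tilde V)$.
By the choice of $H$, it comes from an extension
\begin{equation}\label{approx}
0 \to \tilde V \to \tilde N \to \tilde P \to 0.
\end{equation}
Then $\sExt^i(\tilde N,\cO_{\tilde X})=0$ for all $i>0$, so $\tilde N$ is Cohen-Macaulay.
We put $P'=N \oplus \Theta_X$.

We have $\cE(P,P)=0$ by Lemma~\ref{depth}.
The exact sequences
\begin{gather*}
\cE(P,P) \to \cE(N,P) \to \cE(V,P)=0, \\
0=\cE(N,V) \to \cE(N,N) \to \cE(N,P)
\end{gather*}
show that $\cE(P',P')=\cE(N,N)=0$.
Hence $P'$ is modifying by Lemma~\ref{depth}.

Let $\cK=\sHom(P',P)$.
Since $\cE(P',V)=0$, the sequence \eqref{approx} gives a locally projective resolution
\[
0 \to \sHom(P',V) \to \sHom(P',N) \to \cK \to 0
\]
over $\sEnd(P')$.
Therefore $R\sHom_{\sEnd(P')}(\cK,\cK)$ is represented by the complex $\sHom(N,P) \to \sHom(V,P)$.
Its kernel is $\sEnd(P)$, and its cokernel is contained in $\cE(P,P)=0$.
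Thus Lemma~\ref{criterion}, with $g$ the identity, gives the functor.

If $\tilde X$ is smooth, then $\tilde N$ is locally free, and the last assertion follows as in \eqref{morita}.
\end{proof}

Next we push a modifying sheaf down to the base of a flip or a flop.

\begin{Prop}\label{down}
Let $h: X \to Z$ be a small projective birational morphism from a terminal threefold to a variety with rational singularities.
Assume that $K_X$ is $h$-nef.
Then, for any modifying sheaf $P$ on $X$, there are a modifying sheaf $Q$ on $Z$ and a fully faithful functor $\Perf(X,P) \to \Perf(Z,Q)$.
\end{Prop}

\begin{proof}
We write $K=K_X$.
By Lemma~\ref{enlarge}, we may assume that $\cO_X(kK) \in \add P$ for all $k$.
By the base point free theorem, we may assume that the invertible sheaf $\cO_X(rK)$ is $h$-generated.
We have
\begin{equation}\label{KV}
R^1h_*\cO_X(kK)=0 \quad (k \ge 0),
\end{equation}
by the vanishing theorem for $k \ge 1$ and by the rationality of the singularities for $k=0$.
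Since $R^2h_*=0$, the following holds for coherent sheaves:

\medskip
\noindent $(*)$ If $\cF \to \cG$ has a cokernel of finite length and $R^1h_*\cF=0$, then $R^1h_*\cG=0$.
\medskip

Take an $h$-very ample divisor $H$ such that $P(H)$ is $h$-generated, and put $T_r=P(H) \oplus P(2H)$.
We shall define $T_k \in \add P$ for $k=r-1,\dots,0$ such that
\begin{equation}\label{kill}
R^1h_*\sHom(T_k,\cO_X(lK))=0 \quad (k \le l<r).
\end{equation}

Suppose that $T_{k+1}$ is given.
Let $L_k=\cO_X(kK+h^*A)$, where the Cartier divisor $A$ on $Z$ is so ample that $H^2(Z,h_*\sHom(T_{k+1},L_k))=0$.
The sheaf $R^1h_*\sHom(T_{k+1},L_k)$ has finite length, and a set of its generators lifts to $H^1(X,\sHom(T_{k+1},L_k))$.
The lifted classes define a locally split extension
\begin{equation}\label{universal}
0 \to L_k^{\oplus s} \to T'_k \to T_{k+1} \to 0.
\end{equation}
We put $T_k=T'_k \oplus L_k$.

To check \eqref{kill}, we apply $Rh_*\sHom(-,\cO_X(lK))$ to \eqref{universal}.
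We have $R^1h_*\sHom(L_k,\cO_X(lK))=0$ by \eqref{KV}.
The term $R^1h_*\sHom(T_{k+1},\cO_X(lK))$ vanishes for $l>k$ by induction.
For $l=k$, the connecting homomorphism maps onto it by construction.
This proves \eqref{kill}.

Let $T=T_0$.
Since $\cO_X(rK)$ and $T_r$ are $h$-generated, \eqref{kill} and $(*)$ imply
\[
R^1h_*\sHom(T,\cO_X(lK))=R^1h_*\sHom(T,T_r(lK))=0 \quad (l \ge 0).
\]
The sheaf $T$ has a locally split filtration whose factors are $T_r$ and copies of the $L_k$.
Therefore
\begin{equation}\label{tilting}
R^1h_*\sEnd(T)=R^1h_*\sHom(T,T(K))=0.
\end{equation}

We put $Q=h_*T$.
Since $h$ is small, $Q$ is reflexive and $\sEnd(Q)=h_*\sEnd(T)=Rh_*\sEnd(T)$.
The sheaf $\sEnd(T)$ is Cohen-Macaulay because $T \in \add P$.
Its $\omega_X$-dual is $\sHom(T,T(K))$, since both are reflexive and they agree outside a finite set.
By duality,
\[
R\sHom(\sEnd(Q),\omega_Z) \cong Rh_*\sHom(T,T(K)).
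\]
The right hand side is concentrated in degree $0$ by \eqref{tilting}.
Hence $Q$ is modifying.

Finally, let $\cA=\sEnd(P)$ and $\cK=\sHom(P,T)$, so that $R\sHom_{\cA}(\cK,\cK)=\sEnd(T)$.
The sequences \eqref{universal} remain exact under $\sHom(P,-)$.
Hence the thick subcategory generated by $\cK$ contains $\sHom(P,T_k)$ for $k=0,\dots,r$ successively.
In particular it contains $\cA(H)$ and $\cA(2H)$.

The fibers of $h$ have dimension at most $1$, so $\cO_X(H) \oplus \cO_X(2H)$ is a generator over any affine open subset of $Z$ (\cite[Lemma~3.2.2]{VdB}).
Then $\cA(H) \oplus \cA(2H)$ is a generator for $\cA$-modules.
By Lemma~\ref{criterion}, we obtain $\Perf(Z,Q) \cong \Perf(X,P)$.
\end{proof}

To pull a sheaf up along a contraction of a divisor to a point, we have to choose its extension over the divisor.

\begin{Lem}\label{langton}
Let $g: X \to Z$ be a divisorial contraction which maps its exceptional divisor $E$ to a point.
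Then any non-zero reflexive sheaf on $X$ agrees on $X \setminus E$ with a reflexive sheaf $P$ having the following property.
Let $\Sigma \subset E$ be a finite set such that $X$ is smooth and $P$ is locally free along $E^{\circ}=E \setminus \Sigma$.
Then
\[
H^1_{E^{\circ}}(X \setminus \Sigma,\sHom(P,P(lK_X)))=0 \quad (l=0,1).
\]
\end{Lem}

\begin{proof}
We fix a very ample linear system on the integral projective surface $E$.
For a torsion free sheaf $\cF$ on $E$, we define the slope by $\mu(\cF)=\chi(\cF|_C)/\operatorname{rank}\cF$, where $C$ is a general member of the system.
Harder-Narasimhan filtrations exist for this slope (\cite[\S 1.6]{HL}).
The maximal and minimal slopes depend only on the restriction of $\cF$ to the complement of a finite set.

For a reflexive sheaf $P$ on $X$, let $P_E$ be $P \otimes \cO_E$ modulo torsion.
We denote its maximal and minimal slopes by $\mu^+(P)$ and $\mu^-(P)$.
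Since $C$ avoids the singular points of $X$, we have $\mu^{\pm}(P(D))=\mu^{\pm}(P)+(D,C)$ for any Weil divisor $D$.
We put $d=-(E,C)>0$.

We claim that we can achieve
\begin{equation}\label{spread}
\mu^+(P)-\mu^-(P)<d.
\end{equation}
Suppose that this fails.
Let $\cG$ be the last Harder-Narasimhan quotient of $P_E$, and let $\cF \ne 0$ be the kernel of $P_E \to \cG$.
The kernel $P'$ of $P \to \cG$ is reflexive, because the only associated point of $\cG$ has codimension $1$ in $X$.
Outside a finite set, there is an exact sequence
\[
0 \to \cG(-E) \to P'_E \to \cF \to 0.
\]
The first term is semistable of slope $\mu^-(P)+d \le \mu^+(P)$.
The Harder-Narasimhan slopes of $\cF$ lie in the interval $(\mu^-(P),\mu^+(P)]$.
Hence $\mu^+(P') \le \mu^+(P)$ and $\mu^-(P')>\mu^-(P)$.
The denominators of the slopes are bounded by the rank of $P$.
Therefore we reach \eqref{spread} after finitely many such replacements.

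The local cohomology group in question is the space of sections of the sheaf of principal parts along $E^{\circ}$.
This sheaf has an exhaustive filtration with factors
\[
\sHom(P,P(lK_X+nE))|_{E^{\circ}} \quad (n \ge 1).
\]
We have $(K_X,C)=-ad<0$.
Thus $\mu^+(P(lK_X+nE)) \le \mu^+(P)-d<\mu^-(P)$, and none of the factors has a non-zero section.
\end{proof}

\begin{Prop}\label{up}
Let $g: X \to Z$ be either a divisorial contraction or a small projective birational morphism from a terminal threefold.
Then, for any modifying sheaf $Q$ on $Z$, there is a modifying sheaf $P$ on $X$ such that $Rg_*\sEnd(P) \cong \sEnd(Q)$ as algebras.
In particular, there is a fully faithful functor $\Perf(Z,Q) \to \Perf(X,P)$.
\end{Prop}

\begin{proof}
Let $P$ be the reflexive hull of $g^*Q$.
If $g$ contracts a divisor to a point, then we change $P$ according to Lemma~\ref{langton}.
In the other cases, the fibers of $g$ have dimension at most $1$.
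We put $\cA=\sEnd(P)$ and $\cA'=\sHom(P,P(K_X))$.

Over the complement of a finite subset of $Z$, both varieties are smooth, $Q$ is locally free, and $P=g^*Q$.
There the projection formula gives
\begin{equation}\label{generic}
Rg_*\cA=\sEnd(Q), \qquad Rg_*\cA'=\sHom(\sEnd(Q),\omega_Z).
\end{equation}
The assertions are local on $Z$.
So we may assume that $Z$ is affine and that the finite subset is a single point $z$.

Let $F=g^{-1}(z)$ and $U=X \setminus F$.
Both $\sEnd(Q)$ and its $\omega_Z$-dual have depth $3$ at $z$.
Hence \eqref{generic} implies
\begin{equation}\label{punctured}
H^0(U,\cA)=\operatorname{End}(Q), \qquad H^1(U,\cA)=H^1(U,\cA')=0.
\end{equation}

Let $\Sigma \subset F$ be the finite set where $X$ is singular or $P$ is not locally free.
We put $X^{\circ}=X \setminus \Sigma$ and $F^{\circ}=F \setminus \Sigma$.
Then
\begin{equation}\label{key}
H^1_{F^{\circ}}(X^{\circ},\cA)=H^1_{F^{\circ}}(X^{\circ},\cA')=0.
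\end{equation}
Indeed, this is Lemma~\ref{langton} if $F$ is a divisor.
Otherwise it holds because $F^{\circ}$ has codimension at least $2$ in the smooth variety $X^{\circ}$.

By \eqref{punctured} and \eqref{key}, we have
\[
H^0(X^{\circ},\cA)=\operatorname{End}(Q), \qquad H^1(X^{\circ},\cA)=H^1(X^{\circ},\cA')=0.
\]
Since $\cA$ has depth at least $2$, it follows that $H^0(X,\cA)=\operatorname{End}(Q)$ and $H^1(X,\cA)=0$.

Now we consider the complex $c=R\sHom(\cA,\omega_X)$, whose restriction to $X^{\circ}$ is $\cA'$.
Its dual is the sheaf $\cA$, so local duality gives $H^i_{\Sigma}(X,c)=0$ for $i<3$.
Therefore
\[
H^1(X,c)=H^1(X^{\circ},\cA')=0, \qquad H^1_F(X,c)=H^1_{F^{\circ}}(X^{\circ},\cA')=0.
\]
By \eqref{duality}, the first equality gives $H^2_F(X,\cA)=0$, and the second gives $H^2(X,\cA)_z=0$.
The fibers of $g$ have dimension at most $2$, so we have proved that $Rg_*\cA=\sEnd(Q)$.

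The exact sequence
\[
H^1_{F^{\circ}}(X^{\circ},\cA) \to H^2_{\Sigma}(X,\cA) \to H^2_F(X,\cA)
\]
shows that $H^2_{\Sigma}(X,\cA)=0$.
Thus $P$ is modifying.
The functor is obtained from Lemma~\ref{criterion} with $\cK=\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{steps}]
We put $P_m=\Theta_Y$.
By descending induction, we construct modifying sheaves $P_{i-1}$ on $X_{i-1}$ and fully faithful functors $\Perf(X_i,P_i) \to \Perf(X_{i-1},P_{i-1})$.
For a divisorial contraction, we use Proposition~\ref{up}.
For a flip or a flop $X_{i-1} \to Z \leftarrow X_i$, we apply Proposition~\ref{down} to $X_i \to Z$, and then Proposition~\ref{up} to $X_{i-1} \to Z$.
Together with \eqref{morita} and Lemma~\ref{enlarge}, we obtain a fully faithful functor
\[
\Phi: \Perf(\tilde Y) \cong \Perf(X_m,P_m) \to \Perf(X_0,P_0) \to D^b(\coh(\tilde X)).
\]

Assume that $\tilde Y$ is smooth.
Then $D^b(\coh(\tilde Y))$ is idempotent complete and has a strong generator (\cite{BF}).
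Both stacks are smooth and are proper over $\operatorname{Spec} R$, so the total Ext modules in both categories are finite over $R$.
Under these conditions, an $R$-linear cohomological functor $\mathcal{H}$ on $D^b(\coh(\tilde Y))$ is representable if $\bigoplus_i \mathcal{H}(a[i])$ is finite over $R$ for every $a$ (\cite{BV}, \cite[Corollary~4.18]{Rouquier}).
We apply this to $\operatorname{Hom}(\Phi(-),b)$ for each object $b$.
It follows that $\Phi$ has a right adjoint, which gives the semi-orthogonal decomposition.
\end{proof}

\section{Derived McKay correspondence}

It remains to pass from an arbitrary smooth orbifold to a terminal one.
For $[\mathbf{C}^3/G]$, the following proposition is contained in \cite[Theorem~1]{GL3}.
The global version rests on the same two results, those of \cite{BKR} and \cite{logcrep}.

\begin{Prop}\label{terminalize}
Let $(X,B)$ and $\cX$ be as in Theorem~\ref{global}.
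Then there are a projective birational morphism $X' \to X$ from a threefold with only terminal quotient singularities and a fully faithful functor $D^b(\coh(\tilde X')) \to D^b(\coh(\cX))$.
\end{Prop}

\begin{proof}
Let $e(X,B)$ be the number of exceptional prime divisors over $X$ whose discrepancy for $(X,B)$ is at most $0$.
It is finite (\cite[Proposition~2.36]{KM}), and we use induction on it.

The functors below are given by kernels on fiber products of stacks which are proper over a common base.
Their adjunction morphisms commute with \'etale base change.
Hence their full faithfulness can be checked \'etale locally on the base.

Let $\cX_0$ be the stack associated to $(X,0)$.
The natural morphism $\cX \to \cX_0$ divides each chart by the subgroup generated by quasi-reflections, so the derived direct image of $\cO_{\cX}$ is $\cO_{\cX_0}$.
Thus the pull-back is fully faithful.
Since $e(X,0) \le e(X,B)$, we may assume that $B=0$.
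We may also assume that $X$ is not terminal.
We write $\cX$ \'etale locally as $[U/\Gamma]$, where $\Gamma \subset GL(3,\mathbf{C})$ is a stabilizer, and put $\Gamma_0=\Gamma \cap SL(3,\mathbf{C})$.

Assume first that $\Gamma_0 \ne 1$ at some point.
The stacks $[(U/\Gamma_0)/(\Gamma/\Gamma_0)]$ glue to the stack $\mathcal{Z}$ of index one covers of $X$.
By \cite[Theorem~1.2]{BKR}, the Hilbert scheme of $\Gamma_0$-clusters in $U$ is a crepant resolution of $U/\Gamma_0$, and the universal cluster defines a derived equivalence.
This is the main component of the Hilbert scheme of the stack $[U/\Gamma_0]$, and its formation commutes with \'etale base change (cf. \cite{CT}).

Hence we obtain a smooth stack $\cX_1$, projective and crepant over $\mathcal{Z}$, with $D^b(\coh(\cX_1)) \cong D^b(\coh(\cX))$.
It is associated to a pair $(X_1,B_1)$ which is crepant over $X$.
The morphism $X_1 \to X$ is not finite and $X$ is $\mathbf{Q}$-factorial, so there is an exceptional divisor.
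Its discrepancy is at most $0$ because $B_1$ is effective.
Thus $e(X_1,B_1)<e(X,0)$.

Assume next that the determinant is injective on every stabilizer, so that the stabilizers are cyclic.
By the Reid-Tai criterion (\cite{Reid}), some stabilizer contains an element $\gamma \ne 1$ with eigenvalues $\exp(2\pi i a_j)$ such that $0 \le a_j<1$ and $a_1+a_2+a_3 \le 1$.
Any stabilizer contains at most one element with these eigenvalues.

In a chart where such an element exists, we consider the monomial valuation with weights $(a_1,a_2,a_3)$ in eigencoordinates.
It does not depend on the coordinates.
Indeed, every monomial of an eigenfunction with eigenvalue $\exp(2\pi i a_j)$ has weight congruent to $a_j$ modulo $1$, hence at least $a_j$.
Therefore the corresponding weighted blowing ups of the $U/\Gamma$ glue to a projective birational morphism $f: X_1 \to X$.

The variety $X_1$ has only quotient singularities, $K_{X_1} \le f^*K_X$, and $e(X_1,0)<e(X,0)$.
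\'Etale locally, $f$ is either an isomorphism or a toric contraction of one prime divisor.
Let $\cX_1$ be the stack associated to $(X_1,0)$.
By \cite[Theorem~4.2]{logcrep}, pull-back and push-forward through the normalization of $\cX_1 \times_X \cX$ give a fully faithful functor $D^b(\coh(\cX_1)) \to D^b(\coh(\cX))$.

In both cases we conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
We take $X'$ as in Proposition~\ref{terminalize}.
It is $\mathbf{Q}$-factorial and terminal, and we run a minimal model program for $X'$ over $S$ (\cite{Mori}, \cite{KM}).
Since $X'$ is birational over $S$ to the minimal model $Y$, the program ends with a minimal model $Y'$.
The birational map $Y' \dashrightarrow Y$ is a composition of flops over $S$ (\cite{Kollar}, \cite[Chapter~6]{KM}).

Theorem~\ref{steps} and Proposition~\ref{terminalize} now give fully faithful functors
\[
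\Perf(\tilde Y) \to D^b(\coh(\tilde X')) \to D^b(\coh(\cX)).
\]
If $\tilde Y$ is smooth, then the composition has a right adjoint by the argument at the end of the proof of Theorem~\ref{steps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{McKay} and Corollary~\ref{minimality}]
For the theorem, we apply Theorem~\ref{global} to $\cX=[\mathbf{C}^3/G]$ and $S=X=\mathbf{C}^3/G$.
For the corollary, we apply it to $\cX=X$, noting that $K_Y$ is numerically trivial over $S$.
\end{proof}

\end{document}
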